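# $L^p$ estimates for the biest along arbitrary monotone curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the biest and its analogues of every order stay bounded, with uniform constants, when each frequency variable is reparametrized by an arbitrary nondecreasing function. We determine exactly the exponents for which this holds (Theorem 1.2), and do the same for the characteristic functions of all connected sublattices of $\mathbb R^n$ (Theorem 1.3). The only time-frequency theorem used in the proof is the variational Carleson theorem.

## 1. Introduction

For a bounded measurable function $m$ on $\mathbb R^n$ and Schwartz functions $f_1,\dots,f_n$ on $\mathbb R$, put
$$T_m(f_1,\dots,f_n)(x):=\int m(\xi)\,\hat f_1(\xi_1)\cdots\hat f_n(\xi_n)\,e^{2\pi ix(\xi_1+\dots+\xi_n)}\,d\xi ,$$
and write $T_L$ when $m=\chi_L$. We are concerned with the estimate
$$\|T_L(f_1,\dots,f_n)\|_p\le C\prod_{j=1}^n\|f_j\|_{p_j},\qquad \frac1p=\sum_{j=1}^n\frac1{p_j}.\tag{1.1}$$
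The half-plane $\{\xi_1<\xi_2\}$ corresponds to the bilinear Hilbert transform, for which Lacey and Thiele [LT] proved (1.1) when $1<p_j\le\infty$ and $2/3<p<\infty$. The next case is the "biest", which occurs in eigenfunction expansions for Schrödinger operators. It was treated by Muscalu, Tao and Thiele [MTT1].

**Theorem 1.1** ([MTT1]). *Let $L=\{\xi_1<\xi_2<\xi_3\}$. Then (1.1) holds if $1<p_j\le\infty$, $p<\infty$, and $(1/p_1,1/p_2,1/p_3,1-1/p)$ lies in a certain explicit open polytope $\mathbf D$.*

On $\mathbf D$ one has $1/p_1+1/p_2<3/2$ and $1/p_2+1/p_3<3/2$. We shall show that the flatness of the faces of $L$ is irrelevant, and that only their monotonicity matters. Our main result is the following.

**Theorem 1.2.** *Let $n\ge2$ and $1\le p_1,\dots,p_n\le\infty$. The estimate (1.1) holds with one constant $C$ for all the sets*
$$L=\{\gamma_1(\xi_1)<\gamma_2(\xi_2)<\dots<\gamma_n(\xi_n)\},\qquad \gamma_j:\mathbb R\to\mathbb R\ \text{ nondecreasing},$$
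*if and only if*
$$1<p_j<\infty\quad(1\le j\le n),\qquad \frac1{p_j}+\frac1{p_{j+1}}<\frac32\quad(1\le j<n).\tag{1.2}$$

No continuity, convexity or comparability of slopes is assumed. For $n=3$ the range (1.2) contains all the exponents of Theorem 1.1 with finite $p_j$. It also contains others, such as those with $(1/p_1,1/p_2,1/p_3)$ near $(1,0,1)$. We do not recover the cases $p_j=\infty$ of Theorem 1.1, which are false in this generality.

One can also dispense with the common parameter. A *sublattice* of $\mathbb R^n$ is a set closed under coordinatewise maximum and minimum. Any system of inequalities $\xi_j>\gamma_{ij}(\xi_i)$, with unrelated nondecreasing functions $\gamma_{ij}$, defines a sublattice.

**Theorem 1.3.** *Let $n\ge2$ and $1\le p_1,\dots,p_n\le\infty$. The estimate (1.1) holds with one constant $C$ for all connected sublattices $L\subset\mathbb R^n$ if and only if $1<p_j<\infty$ for all $j$ and $1/p_i+1/p_j<3/2$ for all $i\ne j$.*

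In the application to eigenfunctions the inputs are square integrable, so we single out that case.

**Corollary 1.4.** *For every connected sublattice $L\subset\mathbb R^n$, the operator $T_L$ maps $L^2\times\dots\times L^2$ to $L^{2/n}$, with a bound depending only on $n$.*

Flat simplices of every length were treated for $L^2$ inputs in [MTT2]. Jung [J] allowed more general trilinear symbols with the same flat singular set. In the bilinear case, bounds uniform in the slope of a line go back to [Th], [GL1] and were extended to $p>2/3$ in [UW]. For curved boundaries there are results for the disc [GL2], for certain convex curves and staircases [ST], [C], and for non-degenerate Lipschitz curves in the local $L^2$ range [CHL]. Recent preprints [B1], [B2], [B3] extend the bounds for the bilinear Hilbert transform itself to $p>1/2$. By Section 10, that extension has no uniform analogue even for smooth curves of slope close to $1$.

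We prove a stronger statement, which is suited to induction on $n$. For an interval $J$, let $Z_J:=T_{L(J)}(f_1,\dots,f_n)$, where $L(J)$ is the part of $\{\gamma_1(\xi_1)<\dots<\gamma_n(\xi_n)\}$ on which every $\gamma_j(\xi_j)$ lies in $J$. For any function $J\mapsto Y_J$ of intervals, put
$$\|Y\|_{V^q}:=\sup\Big(\sum_i|Y_{J_i}|^q\Big)^{1/q},$$
the supremum being over finite families of disjoint intervals.

**Theorem 1.5.** *Let $n\ge1$, assume (1.2), and let $0<1/q<\sum_j\min(\frac12,1-\frac1{p_j})$. If the $\gamma_j$ are increasing diffeomorphisms of $\mathbb R$ and $\hat f_j\in C_c^\infty$, then*
$$\big\|\,\|Z\|_{V^q}\big\|_p\le C\prod_j\|f_j\|_{p_j},$$
*with $C$ depending only on $q,p_1,\dots,p_n$.*

For $n=1$ this is the variational Carleson theorem [OSTTW]. For $n=2$ and a flat boundary, estimates of this kind were proved by Do, Muscalu and Thiele [DMT]. They also observed that Lyons' theory of rough paths [Ly] leads to higher orders in a certain range of exponents, and we take this point of view from them.

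Lyons' argument bounds an iterated integral by those of lower order when the reciprocal variation exponents add up to more than $1$. We use orthogonality to lower this threshold to $1/2$. The same gain occurs for martingales, in Lê's stochastic sewing lemma [Lê]; see also [FZ]. The difficulty here is that the natural partitions of the frequency axis depend on $x$. We therefore construct them along a random walk converging to $x$, whose steps have a band-limited density. The resulting errors are sums over trees in the sense of [LT], and we estimate them by a paraproduct decomposition.

## 2. Notation

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $n$ and on the various exponents, but not on the $f_j$ or the $\gamma_j$. Constants that may depend on these functions are written $C_f$. Throughout, $N$ is an arbitrarily large exponent and $P$ is an arbitrary exponent in $[2,\infty)$.

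Intervals are called disjoint if their interiors are, and $cI$ is the concentric dilate of $I$. The spectrum of a function is the support of its Fourier transform. We write $m(D)$ for a linear Fourier multiplier and $\mathcal M$ for the Hardy–Littlewood maximal operator.

Fix a smooth even function $\phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\phi_k=\phi(2^{-k}\cdot)$ and $\psi_k=\phi_k-\phi_{k-1}$. Fix also a Schwartz probability density $\mu$ with spectrum in $[-\frac1{16},\frac1{16}]$, and put $\mu_k=2^k\mu(2^k\cdot)$.

A *control* is a nonnegative superadditive function $\omega(J)$ of intervals which is continuous in the endpoints. For $s\le u\le t$ put $\delta Y_{s,u,t}=Y_{[s,t]}-Y_{[s,u]}-Y_{[u,t]}$. If $|\delta Y_{s,u,t}|\le\omega([s,t])^\theta$ and $J$ is partitioned into $J_1,\dots,J_l$, then
$$\Big|Y_J-\sum_{i=1}^lY_{J_i}\Big|\le\sum_{i=1}^{l-1}\Big(\frac{2\omega(J)}i\Big)^\theta .\tag{2.1}$$
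This is L. C. Young's argument: among $i+1$ intervals there are two neighbours whose union has control at most $2\omega(J)/i$, and one merges them.

**Theorem 2.1** ([OSTTW]). *Let $\mathcal V_qf(x)$ be the $V^q$ norm of $J\mapsto\chi_J(D)f(x)$. If $1<p<\infty$ and $q>\max(2,p')$, then $\|\mathcal V_qf\|_p\lesssim\|f\|_p$.*

We use the Fefferman–Stein inequality [FS] in the form
$$\Big\|\sum_ic_i(\mathcal M\chi_{I_i})^A\Big\|_r\lesssim\Big\|\sum_ic_i\chi_{I_i}\Big\|_r\qquad\big(c_i\ge0,\ 0<r<\infty,\ A>\max(1,1/r)\big).\tag{2.2}$$

A *sawtooth* is a sequence $[0,1)=\Omega_0\supset\Omega_1\supset\cdots$, eventually empty, in which $\Omega_k$ is a union of dyadic intervals of length $2^{-k}$. We put $v_k=\mu_k*\chi_{\Omega_k}$ and $d_k(x)=1+2^k\operatorname{dist}(x,\Omega_k)$. The next lemma is standard Littlewood–Paley theory, and is proved in the Appendix.

**Lemma 2.2.** *Let $A\ge1$, and let $k$ range over the indices with $\Omega_k\neq\emptyset$.*

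(a) *We have $\big\|(1+|x|)^A\sum_kd_k^A|v_k-v_{k+1}|\big\|_P\lesssim1$.*

(b) *If $g$ is bounded and $|\phi_k(D)g|\le d_k^A$ for all $k$, then $\big\|(\sum_{k\ge1}\chi_{\Omega_k}|\psi_k(D)g|^2)^{1/2}\big\|_P\lesssim1$.*

(c) *If $F_k$ has spectrum in $[2^{k-1},A2^k]$ and $|F_k|\le d_k^A$, then*
$$\Big\|\sup_K\Big|\sum_{1\le k\le K}\chi_{\Omega_k}F_k\Big|\Big\|_P\lesssim1+\Big\|\Big(\sum_{k\ge1}\chi_{\Omega_k}|F_k|^2\Big)^{1/2}\Big\|_P .$$

## 3. First reductions

In this section we deduce the positive parts of Theorems 1.2 and 1.3 from Theorem 1.5. By dominated convergence and Fatou's lemma, a uniform bound (1.1) passes to bounded almost everywhere limits of symbols. It also passes from $\hat f_j\in C_c^\infty$ to Schwartz functions.

For Theorem 1.2, first replace $\gamma_j$ by $\gamma_j-j\varepsilon$. The resulting sets increase to $L$ as $\varepsilon\downarrow0$. For all but countably many $\varepsilon$, the sets $\{\gamma_{j+1}(\xi_{j+1})-\gamma_j(\xi_j)=\varepsilon\}$ are null. For such $\varepsilon$, mollify each function and add a small positive multiple of the identity. This approximates the symbol almost everywhere by symbols covered by Theorem 1.5.

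For Theorem 1.3, call a set $A\subset\mathbb R^2$ *monotone* if $(s,t)\in A$, $s'\le s$ and $t'\ge t$ imply $(s',t')\in A$. Up to a null set, such a set lies above the graph of a nondecreasing function with values in $[-\infty,\infty]$. It is therefore an almost everywhere limit of sets $\{\gamma(s)<t\}$ with $\gamma$ an increasing homeomorphism.

We use the representation of sublattices from [To]. Put
$$L_{ij}=\{\xi:\ z_i\ge\xi_i\text{ and }z_j\le\xi_j\text{ for some }z\in L\}.$$
Then $L=\bigcap_{i,j}L_{ij}$, because a point of the intersection with witnesses $z^{ij}$ equals $\max_i\min_jz^{ij}$. Since $L$ is connected, $L_{ii}$ restricts $\xi_i$ to an interval. This restriction is a limit of smooth linear multipliers uniformly bounded on $L^{p_i}$, so it can be absorbed into $f_i$. For $i\neq j$, the set $L_{ij}$ is monotone in $(\xi_i,\xi_j)$. It remains to prove the following.

**Lemma 3.1.** *Let $m$ be a product of $e$ factors $\chi_A(\xi_i,\xi_j)$, each with $i\ne j$ and $A$ monotone. For the exponents of Theorem 1.3, $T_m$ has a bound depending only on $e$ and the exponents.*

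*Proof.* We induct on $e$. By approximation, we may assume that each factor is given by an increasing homeomorphism. Regard the factors as the edges of a multigraph on $\{1,\dots,n\}$.

If there is no cycle, we can choose increasing homeomorphisms $\gamma_j$ so that each factor reads $\gamma_i(\xi_i)<\gamma_j(\xi_j)$. Then $m$ is a sum of at most $n!$ symbols from Theorem 1.2, with the indices permuted.

Otherwise there is a cycle, say through $1,\dots,l$, where $l\ge2$. Replacing $\chi_A$ by $1-\chi_A$ reverses an edge, at the cost of a sign and of a product with fewer factors. We may thus assume that the factors on the cycle read
$$t_1<t_2<\dots<t_l<t_{l+1}:=g(t_1),$$
where $g$ and the maps $\xi_j\mapsto t_j$ are increasing homeomorphisms.

Each component of $\{t:g(t)>t\}$ is divided by an orbit of $g$ into half-open cells, and $g$ maps each cell onto the next. Write $s\prec t$ if $s<t$ and the two points lie in one cell. An increasing chain from $t_1$ to $g(t_1)$ changes cell exactly once, so
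$$\chi_{t_1<\dots<t_{l+1}}=\sum_{k=1}^l\ \prod_{1\le j\le l,\ j\ne k}\chi_{t_j\prec t_{j+1}} .$$
The set $\{s\prec t\}$ is the difference of the monotone sets $\{s<t\}$ and $\{s<t,\ s\not\prec t\}$. Expanding, we obtain a bounded number of products with $e-1$ factors. ∎

## 4. Controls

We now begin the proof of Theorem 1.5, by induction on $n$. The case $n=1$ is Theorem 2.1. Let $n\ge2$ and $\|f_j\|_{p_j}=1$, and put $\alpha_j=1/p_j$, $\alpha=1/p$. By (1.2), we can choose $0<\beta_j<\min(\frac12,1-\alpha_j)$ so that
$$\beta_j+\beta_{j+1}>\tfrac12,\qquad\alpha_j+\beta_j>\tfrac12,\qquad\theta:=\sum_j\beta_j>\tfrac1q,\qquad\theta\ne1.\tag{4.1}$$

Let $a_j=\gamma_j^{-1}$. After a common change of parameter we may assume
$$a_1(t)+\dots+a_n(t)=t .$$
After a modulation, we may also assume that every $\hat f_j\circ a_j$ is supported in $[0,T_0]$ for some integer $T_0$.

A *word* is a nonempty set $w=\{i,\dots,j\}$ of consecutive indices. It is *proper* if $w\neq\{1,\dots,n\}$. Put $\alpha_w=\sum_{l\in w}\alpha_l$, $\beta_w=\sum_{l\in w}\beta_l$, $\ell_w(J)=\sum_{l\in w}|a_l(J)|$, and
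$$Z^w_J(x)=\int_{\substack{t_i<\dots<t_j\\ t_i,\dots,t_j\in J}}\ \prod_{l\in w}\hat f_l(a_l(t_l))\,e^{2\pi ixa_l(t_l)}\,da_l(t_l).$$
The function $Z^w_J$ has spectrum in an interval of length $\ell_w(J)\le|J|$, and $|Z^w_J|\le C_f\,\ell_w(J\cap[0,T_0])^{|w|}$. The full word gives $Z_J$, whose spectrum lies in $J$. Cutting the domain of integration at $u$ gives Chen's identity
$$Z^w_{[s,t]}=\sum Z^{w'}_{[s,u]}Z^{w''}_{[u,t]}.\tag{4.2}$$
The sum is over the splittings of $w$ into an initial part $w'$ and a final part $w''$, with $Z^\emptyset=1$.

We need controls that vary slowly in $x$, and we obtain them from Peetre's maximal function. Fix $M>\max_w\max(1,\alpha_w/\beta_w)$. For proper $w$ put
$$\Theta^w_J(x)=\sup_y\frac{|Z^w_J(y)|^{1/\beta_w}}{(1+\ell_w(J)|x-y|)^M},\qquad\omega^w_x(J)=\sup\sum_i\Theta^w_{J_i}(x),\qquad\omega_x=\sum_{w\text{ proper}}\omega^w_x .$$
The second supremum is over disjoint intervals $J_i\subset J$, which may be taken inside $[0,T_0]$. Intervals shorter than $\varepsilon$ contribute at most $C_f\varepsilon$ to it. Hence $\omega_x^w$ is continuous, and so is a control. From the definitions and (4.2),
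$$|Z^w_J(x)|\le\omega^w_x(J)^{\beta_w},\qquad\omega^w_y(J)\le(1+\ell_w(J)|x-y|)^M\omega^w_x(J),\tag{4.3}$$
$$|\delta Z_{s,u,t}(x)|\lesssim\omega_x([s,t])^\theta.\tag{4.4}$$

**Lemma 4.1.** *The positive continuous function $H(x):=\max_{w\text{ proper}}\omega^w_x(\mathbb R)^{\beta_w/\alpha_w}$ satisfies $\|H\|_1\lesssim1$.*

*Proof.* Fix a proper word $w$. By the induction hypothesis there is $q_0<1/\beta_w$ such that $V=\|Z^w\|_{V^{q_0}}$ satisfies $\|V\|_{1/\alpha_w}\lesssim1$.

Suppose that $\Theta^w_J(x)>0$ is attained at $y$. Then
$$|Z^w_J(z)|\le|Z^w_J(y)|(1+\ell_w(J)|y-z|)^{M\beta_w}\qquad\text{for all }z.$$
After a modulation, $Z^w_J$ is its own convolution with a Schwartz function at scale $1/\ell_w(J)$. Differentiating this identity shows that $|Z^w_J|\ge\frac12|Z^w_J(y)|$ on an interval of length $c/\ell_w(J)$ centred at $y$, where $c\sim1$.

For $\lambda\in2^{\mathbb Z}$, call an open rectangle $I\times J$ a *$\lambda$-tile* if $|I|=c/\ell_w(J)$ and $|Z^w_J|>\lambda$ on $I$. For fixed $\lambda$ the lengths $|I|$ are bounded. Selecting greedily by decreasing dyadic size of $|I|$, we obtain a disjoint family $\mathbf P_\lambda$ of $\lambda$-tiles such that every $\lambda$-tile $I\times J$ meets some $I'\times J'\in\mathbf P_\lambda$ with $|I'|\ge|I|/2$.

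Whenever $\Theta^w_J(x)>0$, the last two paragraphs give $\lambda$ and $I'\times J'\in\mathbf P_\lambda$ such that $J'$ meets $J$, $\ell_w(J')\le2\ell_w(J)$, and
$$\Theta^w_J(x)\lesssim\lambda^{1/\beta_w}(\mathcal M\chi_{I'}(x))^M .$$
A given tile arises in this way from at most four disjoint intervals $J$. Therefore
$$\omega^w_x(\mathbb R)\lesssim\sum_\lambda\ \sum_{I'\times J'\in\mathbf P_\lambda}\lambda^{1/\beta_w}(\mathcal M\chi_{I'}(x))^M .$$
By disjointness, $\sum_{\mathbf P_\lambda}\chi_{I'}\le(V/\lambda)^{q_0}\chi_{V>\lambda}$. Hence $\sum_\lambda\sum_{\mathbf P_\lambda}\lambda^{1/\beta_w}\chi_{I'}\lesssim V^{1/\beta_w}$. Now apply (2.2) with $r=\beta_w/\alpha_w$. ∎

If $\theta>1$, the proof ends as in [Ly]. For fixed $x$, the control $\tilde\omega=\sum_wH(x)^{-\alpha_w/\beta_w}\omega^w_x$ has total mass $O(1)$, and $|\delta Z_{s,u,t}(x)|\lesssim H(x)^\alpha\tilde\omega([s,t])^\theta$. Apply (2.1) to partitions whose mesh tends to zero, for which $\sum_iZ_{J_i}\to0$. This gives $\|Z(x)\|_{V^q}\le\|Z(x)\|_{V^{1/\theta}}\lesssim H(x)^\alpha$, as required.

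From now on we therefore assume $\frac12<\theta<1$. Decreasing $q$ if necessary, we also assume $1/\theta<q<2$.

## 5. Localization

Since $\alpha+\theta>1$ by (4.1), we can fix $r$ with $\max(2,p)<r<1/(1-\theta)$. Put
$$Z^{(k)}_J=\sum_{Q\text{ dyadic},\ |Q|=2^k}Z_{Q\cap J}.$$
The local form of Theorem 1.5 is as follows. It requires no normalization of the norms $\|f_j\|_{p_j}$.

**Theorem 5.1.** *Let $E$ be a nonempty closed set on which $\omega_x(\mathbb R)\le1$. Let $v_0,v_1,\dots$ be Schwartz functions, finitely many of them nonzero, such that $v_k$ has spectrum in $[-2^{k-4},2^{k-4}]$. Put $v_{-1}=0$ and*
$$W(x)=\sum_{k\ge0}|v_{k-1}(x)-v_k(x)|\,(1+2^k\operatorname{dist}(x,E))^{2M}.$$
*Assume that $\|(1+|x|)W\|_P\lesssim1$ for every $P$. Then*
$$Y_J:=\sum_{k\ge0}v_k\,(Z^{(k+1)}_J-Z^{(k)}_J)=\sum_{k\ge0}(v_{k-1}-v_k)Z^{(k)}_J$$
*satisfies $\big\|\,\|Y\|_{V^q}\big\|_r\lesssim1$.*

Let us deduce Theorem 1.5. If $2^{k_1}\ge T_0$, we have the absolutely convergent expansion
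$$Z_J=\sum_{k<k_1}\ \sum_{I\text{ dyadic},\ |I|=2^{-k}}(\mu_k*\chi_I)\,(Z^{(k+1)}_J-Z^{(k)}_J).$$
For $m\in\mathbb Z$, let $\mathbf I_m$ consist of those $I$ in this sum with $2^m<\inf_IH\le2^{m+1}$. The maximal elements $I_0$ of $\mathbf I_m$ are disjoint subsets of $\{H>2^m\}$. Let $Y^{I_0}$ be the part of the sum with $I\in\mathbf I_m$ and $I\subset I_0$.

After rescaling $I_0$ to $[0,1)$, these intervals $I$ form a sawtooth, and their closures meet $E=\{H\le2^{m+1}\}$. Multiplying each $f_j$ by $c2^{-m\alpha_j}$, with $c$ a small constant, makes $\omega_x(\mathbb R)\le1$ on $E$. By Lemma 2.2(a), Theorem 5.1 applies to the functions $v_k$ of this sawtooth, even after they are multiplied by a fixed power of $1+x^2$. Undoing the normalizations, we obtain
$$\|Y^{I_0}\|_{V^q}\le2^{m\alpha}\,U_{I_0}\,(\mathcal M\chi_{I_0})^N,\qquad\text{where }\ \|U_{I_0}\|_r^r\lesssim|I_0| .$$

Put $b=(\alpha-1/r)r'>0$. By Hölder's inequality,
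$$\|Z\|_{V^q}\le\Big(\sum_{m,I_0}2^mU_{I_0}^r\Big)^{1/r}\Big(\sum_{m,I_0}2^{mb}(\mathcal M\chi_{I_0})^{Nr'}\Big)^{1/r'} .$$
The first factor is $O(1)$ in $L^r$, by Lemma 4.1. Since $\sum_{m,I_0}2^{mb}\chi_{I_0}\lesssim H^b$, the second factor is $O(1)$ in $L^{r'/b}$, by (2.2) and Lemma 4.1. As $1/r+b/r'=1/p$, Theorem 1.5 follows.

It remains to prove Theorem 5.1.

## 6. Trees

We first estimate the part of $Z$ associated with a single frequency $u$. This is the only place where the relative sizes of the $a_j$ cause difficulty.

**Proposition 6.1** (Tree estimate). *Let $u\in\mathbb R$ and $h>0$. Let $\mathbf B$ be a partition of $[u,\infty)$ into intervals with $|B|\sim h+\operatorname{dist}(u,B)$. Put*
$$\Sigma_t=Z_{[u,t]}-\sum_{B\in\mathbf B}Z_{B\cap[u,t]},\qquad\Sigma^*_\sigma(x)=\sup\{|\Sigma_t(x)|:\ t\ge u,\ \omega_x([u,t])\le\sigma\}.$$
*Then $\int_I(\Sigma^*_\sigma)^P\lesssim\sigma^{\theta P}|I|$ for all $\sigma>0$ and all intervals $I$ of length $1/h$.*

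Reflecting the functions and reversing the order of the indices gives the same statement for $(-\infty,u]$.

*Proof.* By modulations, a dilation and a translation, we may assume $u=0$, $a_j(0)=0$, $h=1$ and $I=[0,1)$. Multiplying $f_j$ by $\sigma^{-\beta_j}$, we may assume $\sigma=1$. We may also restrict to $t\le2^{k_1}$, for an arbitrary large $k_1$. Note that $0\le a_j(t)\le t$ for $t\ge0$.

*Step 1: truncation.* For $k\ge0$ put
$$\tau_w(k)=\min_{j\in w}a_j^{-1}(2^{k+1}),\qquad\omega^{[k]}_x(J)=\sum_{w\text{ proper}}\omega^w_x\big(J\cap[0,\tau_w(k)]\big).$$
These controls increase with $k$, and (4.3) gives
$$\omega^{[k]}_y(J)\lesssim(1+2^k|x-y|)^M\omega^{[k]}_x(J).\tag{6.1}$$

Let $w$ be proper and $J\subset[0,\infty)$. For each $j\in w$, insert into $Z^w_J$ one of the weights $\phi_k,\phi_{k-1},\psi_k$, evaluated at $a_j(t_j)$. We claim that
$$\text{the resulting weighted integral is }O\big(\omega^{[k]}_x(J)^{\beta_w}\big).\tag{6.2}$$
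Indeed, on $[0,\infty)$ each weight is a superposition, of total mass $O(1)$, of functions $\chi_{[0,\lambda_j]}$ with $\lambda_j\le2^{k+1}$. For fixed $\lambda_j$, cut $J$ at the points $a_j^{-1}(\lambda_j)$. This gives $O(1)$ products of factors $Z^{w'}_{J'}$ with $J'\subset J\cap[0,\tau_{w'}(k)]$, and (4.3) applies to each factor.

The function $\Sigma_T$ is an integral over the points $0<t_1<\dots<t_n<T$ whose coordinates do not all lie in one $B\in\mathbf B$. Let $\Sigma_{T,k}$ be this integral with the weight $\prod_j\phi_k(a_j(t_j))$ inserted. For $k\ge1$ put $\Pi_{T,k}=\Sigma_{T,k}-\Sigma_{T,k-1}$. This function has spectrum in $[2^{k-1},n2^{k+1}]$. We claim that
$$\begin{gathered}|\Sigma_{T,0}|\lesssim\omega^{[0]}_x([0,T])^\theta,\qquad|\Pi_{T,k}|\lesssim\omega^{[k]}_x([0,T])^\theta,\\ |\Sigma_{T,k}-\Sigma_{T',k}|\lesssim\omega^{[k]}_x([0,T])^\theta\qquad(2^{k-1}\le T'\le T).\end{gathered}\tag{6.3}$$

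On the support of each integrand, $t_1=\sum_ja_j(t_1)\le\sum_ja_j(t_j)\le n2^{k+1}$. In the last two cases we also have $t_n\ge2^{k-1}$. Thus $[t_1,t_n]$ meets the range $[2^{k-1},n2^{k+1}]$, which we replace by $[0,2n]$ when $k=0$. Call the $O(1)$ intervals of $\mathbf B$ that meet this range *special*.

Cut $[0,T]$ at $T'$ and at the endpoints of the special intervals, and sort the variables according to the pieces. There is no contribution with all variables in one piece. What remains is a sum of $O(1)$ products of weighted integrals of proper words, so (6.2) gives (6.3).

*Step 2: square summability.* Let $J_{k,0}$ be the part of $[0,T]$ covered by the special intervals. For $1\le j\le n$ put
$$J_{k,j}=\{t\in[0,T]:2^{k-1}\le a_j(t)\le2^{k+1}\},\qquad g_j=Z^{\{j\}}_{[0,T]} .$$
For each $0\le j\le n$, the intervals $J_{k,j}$ have bounded overlap as $k$ varies. We claim that at any point $x$ with $\omega^{[k]}_x([0,T])\lesssim1$,
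$$|\Pi_{T,k}|^2\lesssim\sum_{j=1}^n|\psi_k(D)g_j|^2+\sum_{j=0}^n\omega^{[k]}_x(J_{k,j}).\tag{6.4}$$

By telescoping, the weight in $\Pi_{T,k}$ is a sum of $n$ products, the $j$th of which has $\psi_k$ in position $j$. Fix $j$. The corresponding term is the integral over the whole simplex in $[0,T]$, minus the integrals over the simplices in the special intervals. Cut all of these at the endpoints of $J_{k,j}$, and note that $t_j\in J_{k,j}$.

In the integral over the whole simplex, the part in which $t_j$ is the only variable in $J_{k,j}$ is $\psi_k(D)g_j$ times a bounded factor, by (6.2). In all other parts, two consecutive variables lie in $J_{k,j}$. Cut these parts further at the endpoints of the special intervals. The terms with all variables in one piece then cancel against the same terms from the special intervals.

By (6.2) and $\beta_i+\beta_{i+1}>\frac12$, the remaining terms from the whole simplex are $O(\omega^{[k]}_x(J_{k,j})^{1/2})$. The remaining terms from the special intervals are $O(\omega^{[k]}_x(J_{k,0})^{1/2})$, since $\theta>\frac12$. This proves (6.4).

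*Step 3: stopping times.* We define $T(I')$ recursively for dyadic $I'\subset I$ of length $2^{-k}\ge2^{-k_1}$. It is the largest $T$, not exceeding the value at the parent (or $2^{k_1}$ if $I'=I$), such that
$$\sup_{y\in I'}\omega^w_y\big([0,\min(T,\tau_w(k))]\big)\le(1+2n)^M\qquad\text{for every proper }w.$$

Call $I'$ a *top* if $I'=I$ or if $T(I')$ is smaller than the value at the parent. In the latter case the condition fails, for some fixed $w$, for all $T>T(I')$. This forces $\tau_w(k)>T(I')$. The condition for this $w$ then holds automatically on all descendants of $I'$. Consequently each point lies in at most $n^2$ tops.

The descendants of a top $I'$ that have the same value $T=T(I')$ form a rescaled sawtooth $(\Omega_k)$, indexed from the scale of $I'$ onward. By (6.1), $\omega^{[k]}_x([0,T])\lesssim d_k(x)^M$. By (6.2), Lemma 2.2(b) applies to each $g_j$. Superadditivity, used at the last $k$ with $x\in\Omega_k$, gives $\sum_k\chi_{\Omega_k}(x)\,\omega^{[k]}_x(J_{k,j})\lesssim1$. Hence (6.3), (6.4) and Lemma 2.2(c) show that
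$$R_{I'}:=\sup_K\Big|\sum_{|I'|^{-1}<2^k\le2^K}\chi_{\Omega_k}\Pi_{T,k}\Big|\qquad\text{satisfies}\qquad\|R_{I'}\|_P^P\lesssim|I'| .$$
Note that $R_{I'}$ is supported in $I'$.

Finally, let $x\in I$ and $\omega_x([0,t])\le1$. Let $I_k$ be the dyadic interval of length $2^{-k}$ containing $x$. By (4.3), $T(I_k)\ge t$ for all $k$. Let $K\ge0$ be minimal with $t\le2^K$, so that $\Sigma_t=\Sigma_{t,K}$. If $K=0$, then $|\Sigma_t(x)|\lesssim1$ by (6.3). Otherwise $T(I_k)\ge t>2^{K-1}$, and (6.3) gives, at the point $x$,
$$\Sigma_t=O(1)+\sum_{k=1}^K\big(\Sigma_{T(I_k),k}-\Sigma_{T(I_{k-1}),k-1}\big).$$
If $I_k$ is a top, the $k$th term is $O(1)$ by (6.3). Otherwise it equals $\Pi_{T(I_k),k}$. Thus $\Sigma_1^*\lesssim1+\sum_{I'}R_{I'}$ on $I$, and the bounded overlap of the tops completes the proof. ∎

## 7. Random partitions

In Sections 7–9 we work under the hypotheses of Theorem 5.1. Define the control
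$$\bar\omega_x(J)=\sum_{w\text{ proper}}\sup\sum_i\Theta^w_{J_i}(x)\,(1+|J_i|\operatorname{dist}(x,E))^{-M},$$
where the supremum is again over disjoint $J_i\subset J$. It satisfies
$$\bar\omega_x(\mathbb R)\le1,\qquad\omega_x(J)\le(1+|J|\operatorname{dist}(x,E))^M\bar\omega_x(J),\tag{7.1}$$
$$\bar\omega_y(J)\le(1+|J||x-y|)^{2M}\bar\omega_x(J),\tag{7.2}$$
$$\bar\omega_x([s,t])\lesssim\bar\omega_x([s,u])+\bar\omega_x([u,t]).\tag{7.3}$$
The first inequality follows by comparison with the point of $E$ nearest to $x$, and the next two follow from the definitions. For (7.3), at most one $J_i=[s',t']$ has $u$ in its interior. By (4.2), $\Theta^w_{J_i}$ is bounded by a constant times a sum of terms $\Theta^{w'}_{[s',u]}$ and $\Theta^{w''}_{[u,t']}$.

Only the dyadic interval containing $u$ contributes to $\delta Z^{(k)}_{s,u,t}$. Hence (4.4) and (7.1) give
$$|\delta Y_{s,u,t}(x)|\lesssim W(x)\,\bar\omega_x([s,t])^\theta .\tag{7.4}$$
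Also $Y_J=Y_{J\cap[0,T_0]}$, and $Y_J=0$ when $J$ lies in a dyadic interval of length $1$.

**The walk.** Let $y_0$ be distributed according to Lebesgue measure, and let $\zeta_0,\zeta_1,\dots$ be independent with density $\mu$. Put $y_{k+1}=y_k+2^{-k}\zeta_k$ and $x=\lim y_k$. By translation invariance, we get the same $\sigma$-finite measure by choosing $x$ according to Lebesgue measure, independently of the $\zeta_k$. We write $\mathbb E_x$ and $\mathbb P_x$ for expectation and probability with $x$ fixed. Let $\mathcal F_k$ be generated by $y_0,\dots,y_k$.

The variable $2^k(x-y_k)$ is independent of $\mathcal F_k$, and it is also independent of $x$. Its law does not depend on $k$. The Fourier transform of this law is smooth and supported in $[-\frac1{16},\frac1{16}]$, so the law has a Schwartz density. Therefore $\Delta_k:=1+2^k|x-y_k|$ has moments of all orders. Moreover,
$$\text{for }\mathcal A\in\mathcal F_k,\text{ the function }x\mapsto\mathbb P_x(\mathcal A)\text{ has spectrum in }[-2^{k-4},2^{k-4}],\tag{7.5}$$
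because this function is a convolution with the density of $x-y_k$.

**Markers.** Fix $0<\eta\le1$. We construct a finite random set of integers called *markers*. Each marker $u$ has a birth time $k(u)$ and, with two exceptions, a *witness* interval $J_u\ni u$.

At time $0$, mark every integer $u$ for which $J_u=[u-100,u+100]$ satisfies $\bar\omega_{y_0}(J_u)>\eta$. Also mark $0$ and $T_0$, which need no witnesses.

At time $k\ge1$, look for an interval $J$ with integer endpoints and with no marker in its interior, such that
$$50\cdot2^k<|J|\le100\cdot2^k,\qquad\bar\omega_{y_k}(J)>\eta .$$
If there is one, mark a point of $2^k\mathbb Z$ nearest to its centre, with witness $J$. Repeat until no such interval remains. All choices are made by a fixed rule, so that this stage is $\mathcal F_k$-measurable.

The construction has three properties.

* **(M1)** If $k(u)\ge1$, every other marker is at distance at least $24\cdot2^{k(u)}$ from $u$.
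* **(M2)** The witnesses have bounded overlap.
* **(M3)** Let $J$ have integer endpoints and length at least $2$, and let $k\ge0$ be minimal with $|J|\le100\cdot2^k$. If no marker born by time $k$ lies in the interior of $J$, then $\bar\omega_{y_k}(J)\le\eta$.

Only (M2) needs an argument, and only for positive birth times. Consider the markers on one side of a non-integer $t$ whose witnesses contain $t$, and let $u$ be the first of them to be chosen. The later ones lie between $t$ and $u$, and are $24\cdot2^{k(u)}$-separated. Since $|t-u|\le100\cdot2^{k(u)}$, there are $O(1)$ of them.

The intervals between consecutive markers are called *gaps*.

**Blocks.** A dyadic interval $Q$ is *split* by a marker $u$ if $|Q|>2^{k(u)}$ and $u$ lies in the interior of $9Q$. The parent of a split interval is split. The *blocks* are the maximal dyadic intervals that are not split. They partition $\mathbb R$ and have length at least $1$, and no marker is interior to a block. We need four further properties.

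* **(B1)** If $|B|=2^k$, the event that $B$ is a block belongs to $\mathcal F_k$.
* **(B2)** If $B$ is a block and $|B|=2^k\ge2$, then $\bar\omega_{y_l}(9B)\le\eta$ for $l=\max(0,k-3)$.
* **(B3)** For each block $B$, there are $O(1)$ blocks $B'$ with $2B\cap2B'\ne\emptyset$.
* **(B4)** The middle half of a gap $[u,v]$ meets $O(1)$ blocks. The blocks meeting the interior of its first quarter are the same as if $u$ were the only marker, and similarly for its last quarter and $v$.

Property (B1) follows from the definition, and (B2) from (M3). For (B3), suppose that $2B\cap2B'\neq\emptyset$ and $|B'|\le|B|/4$. Then a marker splitting the parent of $B'$ would also split $B$. So $B$ and $B'$ have comparable lengths.

For (B4), a block meeting the middle half has a split parent, and so has length at least $(v-u)/40$. Next, let $Q$ meet the interior of the first quarter and be split by a marker $u'\neq u$. If $u'<u$, then $u$ is interior to $9Q$. The same is true if $u'\ge v$, because then $5|Q|\ge\frac34(v-u)$. In both cases $|u-u'|<9|Q|$ and $|Q|\ge2$, so (M1) gives $|Q|>2^{k(u)}$. Hence $u$ splits $Q$.

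Fix a small $\epsilon>0$, and put $\lambda=C_1\eta^{1-\epsilon}$ with $C_1$ a large constant. Call an outcome *bad* if some gap $\Gamma$ of length at least $2$ has $\bar\omega_x(\Gamma)\ge\lambda$.

**Lemma 7.1.** *For every $x$ we have $\mathbb P_x(\mathrm{bad})\lesssim\eta^N$.*

*Proof.* Starting from $0$, choose consecutive closed intervals $J_1,J_2,\dots$ with $\bar\omega_x(J_i)=\eta^{1-\epsilon}$, until the remaining half-line has smaller control. There are at most $1/\eta$ of them. By (7.3), in a bad outcome some $J_i$ lies in the interior of a gap of length at least $2$.

Let $J$ be the smallest interval with integer endpoints containing $J_i$, and let $k\ge0$ be minimal with $|J|\le100\cdot2^k$. If $|J|\ge2$, then $\bar\omega_{y_k}(J)\le\eta$ by (M3). If $|J|=1$, one of its endpoints is unmarked, and the same inequality follows from the rule at time $0$. By (7.2), $\Delta_k^{2M}\gtrsim\eta^{-\epsilon}$. Since $k$ depends only on $x$ and $i$, a union bound over $i$ proves the lemma. ∎

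The error made in cutting $Y$ into blocks is
$$S_J:=Y_J-\sum_{B\text{ block}}Y_{B\cap J}.$$

**Lemma 7.2.** *There is a random variable $K\ge1$ with $\|W\,\mathbb E_xK^3\|_P\lesssim\eta^{-\epsilon}$ such that, for all $J\subset[0,T_0]$,*
$$|S_J(x)|\lesssim W(x)\,K^3\,\eta^{\theta-2\epsilon}\,\big(1+\bar\omega_x(J)/\eta\big).$$

*Proof.* If $u$ were the only marker, the blocks on either side of $u$ would satisfy the hypothesis of Proposition 6.1 with $h=2^{k(u)}$. Let $K_u$ be the sum, over the two sides, of $\eta^{-\theta}\sum_{j\ge0}4^{-j}\Sigma^*_{2^j\eta}$. This function depends only on $u$ and $k(u)$. Its $L^P$ averages over intervals of length $2^{-k(u)}$ are $O(1)$, and
$$|\Sigma_t(x)|\lesssim K_u(x)\,\eta^\theta\big(1+\omega_x([u,t])/\eta\big)^2 .\tag{7.6}$$
Define
$$K=1+\max_u\big(\Delta_{k(u)}^{2M}+K_u(x)\big)+\eta^{-2}\chi_{\rm bad}.$$

We first bound the moments of $K$. Let $\rho(x)=(1+|x|)^{-2}$, and let $u$ be born at time $k$. Given $\mathcal F_k$, the variable $2^k(x-y_k)$ has a fixed Schwartz density. Together with (7.2), this gives
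$$\mathbb E\big[(\Delta_k^{2M}+K_u(x))^P\rho(x)\,\big|\,\mathcal F_k\big]\lesssim\rho(y_k)\lesssim\eta^{-1}\,\mathbb E\big[\bar\omega_x(J_u)\rho(x)\,\big|\,\mathcal F_k\big].$$
For the markers $0$ and $T_0$ we use only the first inequality. By (M2) and (7.1), $\sum_u\bar\omega_x(J_u)\lesssim1$. Summing over $u$ and using Lemma 7.1, we obtain
$$\int\mathbb E_xK^P\,\rho(x)\,dx\lesssim\eta^{-1}\qquad\text{for every }P.$$
Using this with a very large exponent, Hölder's inequality and the hypothesis on $W$ give $\|W\,\mathbb E_xK^3\|_P\lesssim\eta^{-\epsilon}$.

Now let $J$ lie in a gap $\Gamma=[u,v]$. We claim that
$$|S_J|\lesssim WK^2\eta^{\theta-2\epsilon}.\tag{7.7}$$
If $|\Gamma|=1$, then $S_J=0$. Otherwise $(1+\bar\omega_x(\Gamma)/\eta)^2\lesssim K\eta^{-2\epsilon}$, whether or not the outcome is bad. Note that $S$ also satisfies (7.4), and that it vanishes on subintervals of blocks. By (B4) and symmetry, it therefore suffices to treat $J=[u,t]$ with $t$ in the first quarter of $\Gamma$. In that case
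$$S_J=\sum_k(v_{k-1}-v_k)\sum_{Q\text{ dyadic},\ |Q|=2^k}\Big(Z_{Q\cap J}-\sum_BZ_{B\cap Q\cap J}\Big),$$
where $B$ runs over the blocks of $u$ alone.

The bracket vanishes unless $u\in9Q$. For those $O(1)$ intervals $Q$, write $Q\cap J=[t',t'']$, so that $t''-u\le5\cdot2^k$. By (4.4), the bracket equals $\Sigma_{t''}-\Sigma_{t'}+O(\omega_x([u,t''])^\theta)$. By (7.6) and (7.1), this is
$$O\Big(K\eta^\theta\,(1+2^k\operatorname{dist}(x,E))^{2M}\,(1+\bar\omega_x(\Gamma)/\eta)^2\Big).$$
Summing in $k$ proves (7.7).

Finally, let $J\subset[0,T_0]$ be arbitrary. By (7.2), every witness satisfies $\bar\omega_x(J_u)\gtrsim\eta/K$. By (M2), only $O(1)$ witnesses contain an endpoint of $J$, and the markers cut $J$ into $l\lesssim K(1+\bar\omega_x(J)/\eta)$ pieces. Apply (7.7) to each piece. By (2.1), the error in adding them is $O(Wl^{1-\theta}\bar\omega_x(J)^\theta)$, which is acceptable. ∎

## 8. Energy estimates

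For $\sigma>0$, define the *energy*
$$\Phi_\sigma(x)=\sup\Big(\sum_i|Y_{J_i}(x)|^2\Big)^{1/2},$$
the supremum being over disjoint $J_i\subset[0,T_0]$ with $\bar\omega_x(J_i)\le\sigma$. For $\sigma\le1$, define $\Psi_\sigma$ in the same way, but with at most $2/\sigma$ intervals.

Cutting at the integers and using (2.1) and (7.4) gives the a priori bound
$$|Y_J(x)|\le C_fW(x)\,\bar\omega_x(J)^\theta .\tag{8.1}$$
There are at most $2/\sigma$ disjoint intervals with $\bar\omega_x>\sigma/2$. Sorting intervals by the size of their control therefore gives
$$\Phi_\sigma\le\sum_{j\ge0}\Psi_{2^{-j}\sigma}\quad(\sigma\le1),\qquad\|Y\|_{V^q}\lesssim\sum_{j\ge0}2^{j(1/q-1/2)}\Psi_{2^{-j}}.\tag{8.2}$$
For $\sigma\ge1$ we have $\Phi_\sigma=\Phi_1$.

For a dyadic interval $B\subset[0,T_0]$ with $|B|\ge2$, put
$$\pi_B(x)=\mathbb P_x(B\text{ is a block}),\qquad g_B=\pi_BY_B .$$
Summing over these intervals, put
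$$G=\sum_Bg_B,\qquad\mathcal E=\Big(\sum_B\pi_B|Y_B|^2\Big)^{1/2}.$$
The spectrum of $Y_B$ lies within distance $|B|/32$ of $B$. By (7.5) and (B1), $g_B$ has spectrum in $\frac32B$.

**Lemma 8.1.** *We have $\|G\|_2\lesssim\|\mathcal E\|_2\lesssim\|\Phi_\lambda\|_2+\eta\|\Phi_1\|_2$.*

*Proof.* Since $\mathcal E^2=\mathbb E_x\sum_{B\text{ block}}|Y_B|^2$, the second inequality follows from Lemma 7.1. By Jensen's inequality,
$$\|G\|_2^2\le\sum_{B,B'}\int\mathbb P_x(B\text{ and }B'\text{ are blocks})\,Y_B(x)\overline{Y_{B'}(x)}\,dx .$$
By (7.5) and (B1), the integral vanishes when $2B\cap2B'=\emptyset$. By (B3), the remaining terms contribute $O(\|\mathcal E\|_2^2)$. ∎

The next proposition compares the energy at one level with the energy at a finer level.

**Proposition 8.2.** *For $0<\eta\le\sigma\le1$ we have $\Psi_\sigma\le F_1+F_2$, where*
$$\|F_1\|_2\lesssim\eta^{-\epsilon}\big(\|\Phi_{C\eta^{1-\epsilon}}\|_2+\eta\|\Phi_1\|_2\big),\qquad\|F_2\|_P\lesssim\sigma^{1/2}\eta^{\theta-1-3\epsilon}.$$

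*Proof.* Fix $x$, and a family of at most $2/\sigma$ disjoint intervals $J=[s,t]\subset[0,T_0]$ with $\bar\omega_x(J)\le\sigma$. All $\ell^2$ norms below are taken over this family.

The intervals with $\bar\omega_x(J)\le C\lambda$ contribute at most $\Phi_{C\lambda}$. By (7.3) and continuity, every other $J$ has an initial segment $L$ and a final segment $L'$ which are disjoint and satisfy $\bar\omega_x(L)=\bar\omega_x(L')=\lambda$. We call these segments *windows*.

*Step 1: passage to blocks.* Choose $a\in L$ and $b\in L'$ at random, independently of the walk, using affine copies of one smooth density compactly supported in $(0,1)$. Let $m_L$ and $m_{L'}$ be their distribution functions, and let $c_B$ denote the centre of $B$. By (7.4),
$$Y_J=\sum_{B\text{ block}}\chi_{a<c_B<b}\,Y_B+S_{[a,b]}+O(W\sigma^\theta)+Y_{[s,a]}+Y_{[b,t]}+\mathrm{Ed}_J .$$
Here $\mathrm{Ed}_J$ consists of at most four terms $\pm Y_{J'}$, where $J'$ is a subinterval of the block containing $a$ or $b$.

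Blocks of length $1$ contribute nothing to $\mathrm{Ed}_J$. If the outcome is not bad, a longer block contains no window, and so meets at most two. The $\ell^2$ norm of the last three terms is then $O(\Phi_\lambda)$. In a bad outcome it is $O(\sigma^{-1/2}\Phi_1)$.

Take expectations, and use Minkowski's inequality with Lemmas 7.1 and 7.2. We find that $Y_J$ differs from
$$\sum_B\big(m_L(c_B)-m_{L'}(c_B)\big)g_B\tag{8.3}$$
by an error whose $\ell^2$ norm is at most $C(\Phi_\lambda+\eta\Phi_1)+F_2$, where
$$F_2=C\sigma^{1/2}\eta^{\theta-1-2\epsilon}\,W\,\mathbb E_xK^3 .$$
By Lemma 7.2, $F_2$ obeys the stated bound.

*Step 2: passage to Fourier integrals.* The sum (8.3) equals $(m_L-m_{L'})(D)G-e_L+e_{L'}$, where
$$e_L=\sum_B\big(m_L(D)-m_L(c_B)\big)g_B .$$
The first term is an average of $\chi_{[a,b]}(D)G$. By Hölder's inequality, its $\ell^2$ norm is $O(\sigma^{-\epsilon}\mathcal V_{q_1}G)$, where $1/q_1=\frac12-\epsilon$.

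Put $h=|L|$. Only those $B$ for which $2B$ meets $L$ contribute to $e_L$. In each term, we may multiply the symbol by a bump function adapted to $2B$ and equal to $1$ on $\frac32B$.

If $|B|\le h$, the resulting symbol is $|B|/h$ times a bump function adapted to $2B$. The term is therefore $O(\frac{|B|}h\mathcal Mg_B)$. For each window we have $\sum_B(|B|/h)^2\lesssim1$, and each $B$ occurs for $O(1)$ windows. By the Cauchy–Schwarz inequality, these terms have $\ell^2$ norm $O\big((\sum_B(\mathcal Mg_B)^2)^{1/2}\big)$.

If $|B|>h$, then $L\subset9B$, and the term is bounded by a constant times
$$\int\min\big(|B|,\ h(h|x-z|)^{-N}\big)\,\pi_B(z)|Y_B(z)|\,dz .\tag{8.4}$$
Put $R=(\lambda/\eta)^{1/(2M)}$. We may assume $R\ge4$, by the choice of $C_1$.

Each such $2B$ contains an endpoint of $L$. Hence (B3) gives $\sum_B\pi_B\lesssim1$ for these intervals, and so $\sum_B\pi_B|Y_B|\lesssim\mathcal E$. The region $h|x-z|\ge R/4$ thus contributes $O(R^{1-N}\mathcal M\mathcal E(x))$ to the sum of (8.4) over $B$.

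Suppose instead that $h|x-z|<R/4$, and consider a walk ending at $z$ for which $B$ is a block. With $l$ as in (B2), we have $\bar\omega_{y_l}(L)\le\eta$, whereas $\bar\omega_x(L)=\lambda$. By (7.2), $1+h|x-y_l|\ge R$. Hence $h|z-y_l|\ge R/2$, and for this walk $\Delta_l\gtrsim R|B|/h$. It follows that
$$\pi_B(z)|Y_B(z)|\le\pi_B(z)^{1/2}\mathcal E(z)\lesssim(R|B|/h)^{-N}\mathcal E(z).$$
There are $O(1)$ relevant intervals $B$ of each length, so this region also contributes $O(R^{1-N}\mathcal M\mathcal E(x))$.

For large $N$, the terms with $|B|>h$ therefore add up to $O(\eta\,\mathcal M\mathcal E)$ for each window, and their $\ell^2$ norm is $O(\mathcal M\mathcal E)$. We may thus take
$$F_1=C\Big(\Phi_{C\lambda}+\eta\Phi_1+\eta^{-\epsilon}\mathcal V_{q_1}G+\Big(\sum_B(\mathcal Mg_B)^2\Big)^{1/2}+\mathcal M\mathcal E\Big).$$
Since $\sum_B|g_B|^2\le\mathcal E^2$, the bound for $F_1$ follows from Theorem 2.1 with $p=2$, the maximal theorem, and Lemma 8.1. ∎

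## 9. Proof of Theorem 5.1

Put $\nu=\theta-\frac12>0$. Choose $r_1>r$ and $0<\kappa<\nu/2$ so that
$$r_1(1-\theta+2\kappa)<1,\qquad\theta-2\kappa>1/q .$$
Then take $\epsilon$ much smaller than $\kappa\nu$. By (8.1), the quantity
$$\mathcal K=\sup_{0<\sigma\le1}\sigma^{\kappa-\nu}\|\Psi_\sigma\|_2$$
is finite. By (8.2), $\|\Phi_\sigma\|_2\lesssim\mathcal K\sigma^{\nu-\kappa}$ for all $\sigma>0$. Hence, in Proposition 8.2, $\|F_1\|_2\lesssim\mathcal K\eta^{\nu-\kappa-2\epsilon}$. Taking $\eta=c\sigma^{1+\kappa}$ with $0<c<1$, we obtain
$$\|\Psi_\sigma\|_2\le\big(Cc^{\nu/4}\mathcal K+C(c)\big)\sigma^{\nu-\kappa},$$
where the first constant $C$ does not depend on $c$. Choosing $c$ small shows that $\mathcal K\lesssim1$.

To raise the Lebesgue exponent, let $\tau\ge1$ and apply Proposition 8.2 again, now with $\eta=\sigma\tau^{-r_1}$. Put $\varepsilon_0=1-r_1(1-\theta+2\kappa)>0$. Since $\mathcal K\lesssim1$, we get
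$$\|F_1\|_2\lesssim\sigma^{\nu-2\kappa}\tau^{-r_1(\nu-2\kappa)},\qquad\|F_2\|_P\lesssim\sigma^{\nu-2\kappa}\tau^{1-\varepsilon_0}.$$
Note that $2+2r_1(\nu-2\kappa)=r_1+2\varepsilon_0$. Chebyshev's inequality, with $P$ large, gives
$$\big|\{\Psi_\sigma>\tau\sigma^{\nu-2\kappa}\}\big|\lesssim\tau^{-r_1-2\varepsilon_0}+\tau^{-P\varepsilon_0}\lesssim\tau^{-r_1}.$$
Together with the $L^2$ bound, this yields $\|\Psi_\sigma\|_r\lesssim\sigma^{\nu-2\kappa}$. By (8.2),
$$\big\|\,\|Y\|_{V^q}\big\|_r\lesssim\sum_{j\ge0}2^{j(1/q-\theta+2\kappa)}\lesssim1 .$$
This proves Theorem 5.1. Hence Theorem 1.5 and the positive parts of Theorems 1.2 and 1.3 are proved. ∎

## 10. Necessity of the conditions

Suppose that the uniform estimate of Theorem 1.2 holds. Take $\gamma_i\equiv i$, except for one index $j$ or for two neighbouring indices $j,j+1$.

In the first case, a suitable step function $\gamma_j$ makes $T_L$ the product of a Riesz projection of $f_j$ with the other $f_i$. By the converse of Hölder's inequality, this projection is bounded on $L^{p_j}$. Hence $1<p_j<\infty$.

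In the second case, let $\gamma_j$ and $\gamma_{j+1}$ take values in $(j,j+1)$. The same argument gives the uniform bilinear estimate with exponents $p_j,p_{j+1}$.

For Theorem 1.3 we use the sets $\{\xi_j>0\}$ and $\{\gamma_i(\xi_i)<\gamma_j(\xi_j)\}$, with $\gamma_i,\gamma_j$ increasing homeomorphisms. These are connected sublattices, so the same reductions apply to every pair of indices.

It thus remains to disprove the uniform estimate when $n=2$ and $p\le2/3$. The use of random signs goes back to Lacey's example for model sums [La]; see also [DP] on the critical line for modulation invariant multipliers.

Let $K$ be a large integer and $\hat f_1=\hat f_2=\phi_K$, so that $\|f_1\|_{p_1}\|f_2\|_{p_2}\sim2^{K(2-1/p)}$. Fix a nonzero function $0\le b\in C_c^\infty((0,1))$ and a small constant $c>0$. With independent random signs, put
$$\varrho(t)=\frac cK\sum_{k=1}^K\ \sum_{0\le i<2^{K-k}}\pm\,2^k\,b(2^{-k}t-i).$$
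Then $\varrho$ is supported in $[0,2^K]$ and $|\varrho'|\lesssim c$. Let $\gamma_1$ and $\gamma_2$ be the inverses of $t/2+\varrho(t)$ and $t/2-\varrho(t)$.

With $t=\xi_1+\xi_2$, the condition $\gamma_1(\xi_1)<\gamma_2(\xi_2)$ reads $\xi_1<t/2+\varrho(t)$. Subtracting the operator for the half-plane $\{\xi_1<\xi_2\}$ therefore leaves exactly $\check\varrho(x)=\int\varrho(t)e^{2\pi ixt}dt$. The uniform estimate would give
$$\|\check\varrho\|_p\lesssim2^{K(2-1/p)}.\tag{10.1}$$

On the other hand, for $1\le k\le K$ and $2^{-k-3}\le|x|\le2^{-k-2}$, Khintchine's inequality gives $\mathbb E|\check\varrho(x)|^p\gtrsim(K^{-1}2^{K/2}2^{3k/2})^p$. So for some choice of signs,
$$\|\check\varrho\|_p\gtrsim K^{-1}2^{K/2}\Big(\sum_{k=1}^K2^{k(3p/2-1)}\Big)^{1/p}.$$
If $p<2/3$, this contradicts (10.1) for large $K$, because $2-1/p<\frac12$. If $p=2/3$, the right side is $K^{1/2}2^{K/2}$, which again contradicts (10.1). This completes the proofs of Theorems 1.2 and 1.3. ∎

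## 11. Appendix: Proof of Lemma 2.2

Put $\rho_k(x)=(1+2^k\operatorname{dist}(x,\partial\Omega_k))^{-1}$, and $\rho_k=0$ if $\Omega_k$ is empty. We first show that
$$\Big\|\sum_k\rho_k^2\Big\|_P\lesssim1.\tag{11.1}$$

Let $\mathbf S$ consist of $\Omega_0$ and, for each $k\ge1$, the dyadic intervals of length $2^{-k}$ in $\Omega_{k-1}\setminus\Omega_k$. These intervals have overlap at most $2$. Every point of $\partial\Omega_k$ is an endpoint of some $I\in\mathbf S$ with $|I|\ge2^{-k}$. If $I_j^\pm$ are the two end pieces of $I$ of length $2^{-j}|I|$, it follows that
$$\sum_k\rho_k^2\lesssim\sum_{j\ge0}\ \sum_{I\in\mathbf S,\ \pm}(\mathcal M\chi_{I_j^\pm})^2 .$$
By (2.2), the $j$th term has $L^P$ norm $O(2^{-j/P})$. This proves (11.1).

Since $|v_k-\chi_{\Omega_k}|\lesssim\rho_k^N$, $d_k\le1/\rho_k$ and $1+|x|\lesssim1/\rho_k$, we have
$$(1+|x|)^Ad_k^A\,|v_k-\chi_{\Omega_k}|\lesssim\rho_k^2 .\tag{11.2}$$
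Part (a) follows, because $d_k\le d_{k+1}$ and $\sum_k(\chi_{\Omega_k}-\chi_{\Omega_{k+1}})=\chi_{\Omega_0}$.

For (c), the bounds (11.1) and (11.2) allow us to replace $\chi_{\Omega_k}$ by $v_k$ on both sides. The function $v_kF_k$ has spectrum in $[2^{k-2},(A+1)2^k]$. Split the indices into $O(1)$ arithmetic progressions in which these ranges are well separated. In each progression the partial sums are smooth Fourier truncations of the full sum. The maximal theorem and the Littlewood–Paley inequality now give (c).

For (b), note that $|\psi_k(D)g|\le2d_k^A$ for $k\ge1$. The sum $\sum_{k\ge1}\chi_{\Omega_k}\psi_k(D)g$ telescopes, and is at most $2\chi_{\Omega_0}$ in modulus. By (11.1) and (11.2), the function $\tilde g=\sum_{k\ge1}v_k\psi_k(D)g$ therefore satisfies $\|\tilde g\|_P\lesssim1$.

Let $k\ge3$ and $x\in\Omega_{k+2}$. Then
$$\psi_k(D)g-\psi_k(D)\tilde g=\sum_{|l-k|\le2}\psi_k(D)\big[(1-v_l)\psi_l(D)g\big].$$
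At any point $y$, the function in brackets is bounded by a constant times
$$\rho_l(y)^2+d_l(y)^A\chi_{y\notin\Omega_l}\lesssim\rho_l(x)^2(1+2^k|x-y|)^{A+2}.$$
Consequently, for $k\ge3$,
$$\chi_{\Omega_k}|\psi_k(D)g|\lesssim|\psi_k(D)\tilde g|+\sum_{|l-k|\le2}\rho_l^2+\chi_{\Omega_k\setminus\Omega_{k+2}} .$$
The terms $k=1,2$ are bounded. Part (b) follows from (11.1) and the Littlewood–Paley inequality for $\tilde g$. ∎
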